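\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\abs}[1]{{\left\lvert{#1}\right\rvert}}
\newcommand{\norm}[1]{{\left\lVert{#1}\right\rVert}}
\newcommand{\ang}[1]{{\left\langle{#1}\right\rangle}}
\newcommand{\pa}{{\partial}}
\newcommand{\ep}{{\epsilon}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Counting bouncing ball modes in the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Dirichlet eigenfunctions of the Bunimovich stadium that are close to a separated mode of the central rectangle, with $n$ vertical and $q$ horizontal half-waves. We show that there is a threshold at $q\sim n^{1/4}$. If $q\ll n^{1/4}$, such an eigenfunction exists for most lengths of the rectangle. If $n^{1/4}\ll q\le cn^{1/2}$, then for most lengths there is none within a bounded distance of the predicted energy. In the range $q\le cn^{1/2}$, the number of modes found at their predicted energies below $E$ is therefore $E^{5/8+o(1)}$ for almost every stadium, whereas the physics literature predicts $E^{3/4}$. Below the threshold we prove that each individual eigenvalue obeys a Cauchy limit law. We also show that bouncing ball modes exist, so that quantum unique ergodicity fails, for all lengths outside a set of Hausdorff dimension at most $6/7$.
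\end{abstract}

\maketitle

\section{Introduction}

The Bunimovich stadium $S_L$ is obtained from the rectangle $R=[-L,L]\times[-\pi/2,\pi/2]$ by attaching a half-disc, called a wing, to each vertical side. Its billiard flow is ergodic \cite{Bun}, so a density one sequence of Dirichlet eigenfunctions equidistributes \cite{GL}. The expected exceptions are the bouncing ball modes \cite{OH}. These should resemble the normalized functions
\begin{equation}\label{phi}
\phi_{n,q}=\sqrt{\frac{2}{\pi L}}\,\sin k_q(x+L)\,\sin n\Big(y+\frac\pi2\Big)\,1_R,
\qquad k_q=\frac{\pi q}{2L},
\end{equation}
and have eigenvalues near $E_{n,q}(L)=n^2+k_q^2$. In this paper we ask for which $(n,q)$ such eigenfunctions exist, how many there are, and where their eigenvalues lie.

Burq--Zworski \cite{BZ} showed that eigenfunctions cannot concentrate away from the wings. Burq--Hassell--Wunsch \cite{BHW} proved that a normalized eigenfunction with eigenvalue $\lambda^2$ has norm at least $c\lambda^{-2}$ in the wings, and raised the question of the true rate of decay; see \cite{HM,Chr} for refinements. In the other direction, Hassell \cite{Has} proved that for almost every $L$ some sequence of eigenfunctions keeps a positive fraction of its mass on the bouncing ball orbits. Thus quantum unique ergodicity (QUE) fails; Li--Liu \cite{LL} showed that this is visible in physical space. Most recently, Li--Zworski \cite{LZ} obtained eigenfunctions with all of their mass near the rectangle, for almost every horizontal stretching of a stadium. Their wings are elliptical, and their argument gives neither a rate nor the closeness of an eigenfunction to $\phi_{n,q}$.

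On the number of modes there are only predictions. Tanner \cite{Tan} and B\"acker--Schubert--Stifter \cite{BSS} argued that the modes with $q\lesssim n^{1/2}$ survive, which gives about $E^{3/4}$ of them below energy $E$. L\"ock--B\"acker--Ketzmerick \cite{LBK} used a random wave model to derive a decay rate $q^2n^{-1/2}$, and hence a count $E^{5/8}$, for billiards in which the rectangle ends at a corner. For the stadium they found numerically a rate close to $q^2n^{-1}$, and retained the exponent $3/4$.

Our main result is that the stadium also has the exponent $5/8$, if a mode is required to occur within a bounded distance of its predicted energy. (The mean level spacing is of order one.) We do not want this to depend on a particular quantization rule. We therefore fix a compact interval $I\subset(0,\infty)$ and a number $A\ge1$, and allow any predicted energies
\begin{equation}\label{predicted}
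E^*_{n,q}(L)=E_{n,q}(L)+q^2n^{-1/2}\theta_{n,q}(L),
\end{equation}
where the real functions $\theta_{n,q}$ and their Lipschitz constants are bounded by $A$ on $I$. This covers the replacement of $L$ by an effective length $L+\mathrm{const}\cdot n^{-1/2}$, as in the adiabatic approximation. Let $\Delta=-\pa_x^2-\pa_y^2$, and let $(u,E)$ denote a Dirichlet eigenpair of $S_L$ with $\norm u=1$. For $0<\delta<1$ put
\begin{align*}
\mathcal A_{n,q}(\delta)&=\{L\in I:\ \norm{u-\phi_{n,q}}\le\delta,\ \abs{E-E_{n,q}}\le\delta\ \text{ for some }(u,E)\},\\
\mathcal A^*_{n,q}(\delta)&=\{L\in I:\ \abs{\ang{u,\phi_{n,q}}}\ge\delta,\ \abs{E-E^*_{n,q}}\le A\ \text{ for some }(u,E)\}.
\end{align*}

\begin{theorem}\label{main}
There are $c,C>0$, depending only on $I$ and $A$, such that for $n\ge C$ and $0<\delta<1$,
\begin{align}
\abs{I\setminus\mathcal A_{n,q}(\delta)}&\le C\,\frac{q}{\delta\,n^{1/4}}&&\text{for all }q,\label{exist}\\
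\abs{\mathcal A^*_{n,q}(\delta)}&\le C\,\frac{n^{1/2}}{\delta^2q^2}&&\text{for }q\le cn^{1/2}.\label{nonexist}
\end{align}
Fix $\delta$, and let $N_L(E)$ be the number of pairs $(n,q)$ with $q\le cn^{1/2}$, $E_{n,q}(L)\le E$ and $L\in\mathcal A^*_{n,q}(\delta)$. Then, as $E\to\infty$,
\begin{equation}\label{count}
\int_IN_L(E)\,dL\asymp E^{5/8},\qquad N_L(E)=E^{5/8+o(1)}\ \text{ for almost every }L\in I.
\end{equation}
\end{theorem}

Taking $q=1$ and $\delta=Kn^{-1/4}$ in \eqref{exist}, with $K$ large, we see that almost every stadium has a sequence of eigenfunctions with norm $O(\lambda^{-1/4})$ in the wings. This is an upper bound to set against the lower bound of \cite{BHW}.

Our second theorem locates the eigenvalues below the threshold, and bounds the set of exceptional lengths.

\begin{theorem}\label{second}
There is an absolute constant $\fa\in\mathbb C$, with $\Im\fa>0$, such that the following holds. Let $q=q(n)=o(n^{1/4})$. For $L\in I$ outside a set of measure $o(1)$, there is an eigenfunction $\phi_{n,q}+o(1)$ of $S_L$. If its eigenvalue is written as
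\[
n^2+\Big(\frac{\pi q}{2\big(L+\sqrt{\pi/2n}\;\xi_n(L)\big)}\Big)^2,
\]
then for every $x\in\RR$
\begin{equation}\label{cauchy}
\frac{\abs{\{L\in I:\xi_n(L)\le x\}}}{\abs I}\longrightarrow\frac12+\frac1\pi\arctan\frac{x-\Re\fa}{\Im\fa}.
\end{equation}
Moreover, let $\mathcal X$ be the set of $L>0$ for which there is no sequence of eigenfunctions $u_j$ with $\norm{u_j-\phi_{n_j,1}}\to0$ and $n_j\to\infty$. Then
\begin{equation}\label{dim}
\dim_H\mathcal X\le 6/7 .
\end{equation}
In particular, QUE fails for every $L$ outside a set of dimension at most $6/7$.
\end{theorem}

The mechanism is as follows. A nearly vertical wave is turned back in a layer of width $n^{-1/2}$ at the entrance to the wing. In this layer the Helmholtz equation reduces to a periodically kicked Schr\"odinger equation with no small parameter, whose scattering length is $\fa$. We prove that this model must radiate, which means that $\Im\fa>0$. The mode $\phi_{n,q}$ then has width of order $q^2n^{-1/2}$, and the threshold occurs when this width equals the level spacing.

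Several of our tools are borrowed. Rellich identities in the wing are the method of \cite{BHW}, and the variation of $L$ is that of \cite{Has}. Complexifying a parameter and applying harmonic measure is a form of spectral averaging \cite{Weg}; it was used for bouncing balls in \cite{LZ}. The paraxial reduction comes from the theory of open resonators \cite{Wei} (see \cite{Bog} for polygons), and we solve the model by complex scaling \cite{AC}. It is well known that Herglotz functions produce Cauchy laws \cite{MPS,AW}.

Note that the theorems do not prove the failure of QUE for every $L$. Also, the upper bound in \eqref{count} does not count pairs with $q>cn^{1/2}$, nor eigenfunctions that resemble $\phi_{n,q}$ but lie far from the predicted energy.

\section{Preliminaries to estimates in the wing}

Throughout, $n$ is large and constants may depend on $I$. We work in the symmetry class of $\phi_{n,q}$; projecting an eigenfunction onto this class does not change its inner product with $\phi_{n,q}$. We cut the stadium along its vertical axis and translate, so that the remaining wing is $W=\{x>0,\ x^2+y^2<\pi^2/4\}$. The cut is at $x=-L$, and carries the Neumann condition for odd $q$ and the Dirichlet condition for even $q$. For $x\le0$ we write
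\[
u=\sum u_m(x)e_m(y),\qquad e_m=\sqrt{2/\pi}\,\sin m(y+\pi/2),
\]
where always $m\equiv n \pmod 2$. Written without an argument, $u_m$ and $u_m'$ are evaluated at $x=0$. Put
\[
\sigma=\sqrt{\pi/2n},\qquad\kappa_n=\sigma^{-1},\qquad\kappa_m=\abs{n^2-m^2}^{1/2}\quad(m\ne n).
\]
Then $\kappa_m\gtrsim n^{1/2}$ for all $m$, $\kappa_m\le n$ for $m\le n$, and $\sum_{m\le n}\kappa_m^{-1}\lesssim1$.

For a small constant $c_0$, let
\[
Z=\{z:\ \abs{\Re z-n^2}\le c_0n,\ \abs{\Im z}\le c_0n^{1/2}\}.
\]
Let $S_\infty$ be $W$ with the half-strip $x\le0$ attached. For $z\in Z$, let $\cV_z$ be the space of Dirichlet solutions of $(\Delta-z)u=0$ on $S_\infty$ for which the modes $m>n$ decay, so that $u_m(x)=u_me^{x\sqrt{m^2-z}}$. These solutions are locally $H^2$ up to the boundary, which is $C^{1,1}$. Let $u^\sharp$ be $u$ with the modes $m\le n$ removed in $x<0$. For $m\le n$ we define incoming and outgoing amplitudes
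\[
\alpha_m=\frac{\kappa_mu_m-iu_m'}{2\sqrt{\kappa_m}},\qquad\beta_m=\frac{\kappa_mu_m+iu_m'}{2\sqrt{\kappa_m}},
\]
and we write $\alpha^\perp=(\alpha_m)_{m<n}$, and similarly $\beta^\perp$. Finally, put
\[
\cE=\sum_{m\le n}\big(\abs{u_m'}^2+\kappa_m^2\abs{u_m}^2\big)=2\sum_{m\le n}\kappa_m\big(\abs{\alpha_m}^2+\abs{\beta_m}^2\big),\qquad\cG=\sum_{m>n}\kappa_m\abs{u_m}^2 .
\]

Let $z=E+i\eta$. Green's formula gives
\begin{equation}\label{flux}
\abs\alpha^2-\abs\beta^2=\eta\norm{u^\sharp}^2 .
\end{equation}
If $\chi$ is real and vanishes for large negative $x$, the multipliers $\chi\bar u$ and $\chi(x)g(y)\bar u_y$ give
\begin{gather}
\int\chi\,(\abs{\nabla u}^2-E\abs u^2)=-\tfrac12\int(\Delta\chi)\abs u^2,\label{lagr}\\
\begin{aligned}
2\int\chi g'\abs{u_y}^2+2\Re\int\chi'g\,u_x\bar u_y&=\int_{\pa S_\infty}\chi gN_y\abs{\pa_Nu}^2\\
&\quad-\tfrac12\int\Delta(\chi g')\abs u^2-2\eta\Im\int\chi g\,u\bar u_y .
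\end{aligned}\label{rellich}
\end{gather}
Here $N$ is the outward normal, and in \eqref{lagr} $\chi$ may also depend on $y$.

\begin{lemma}\label{wing}
For $u\in\cV_z$ and $\ell>0$,
\begin{gather*}
\int_{\rm arc}x\abs{\pa_Nu}^2+\norm{u^\sharp_x}^2+\int_{x>1}\abs{\nabla u}^2\lesssim\cE,\qquad\cG\lesssim n^{-1/2}\cE,\\
\norm{u^\sharp}^2\lesssim n^{-3/2}\cE,\qquad\int_{\abs x>\ell}\abs{u^\sharp}^2\lesssim\ell^{-1}n^{-2}\cE .
\end{gather*}
\end{lemma}

\begin{proof}
For $x\ge0$ put $M(x)=\int\abs u^2dy$ and $\mathcal H(x)=\int(\abs{u_x}^2-\abs{u_y}^2+E\abs u^2)\,dy$, and let
\[
\cB=\cE+n^{-1/2}\cG+n^{1/2}\norm u_W\norm{u_x}_W .
\]
The multiplier $\bar u_x$ gives
\[
\mathcal H(x_0)=\int_{{\rm arc},\,x>x_0}N_x\abs{\pa_Nu}^2+O(\abs\eta\norm u_W\norm{u_x}_W).
\]
A mode $m>n$ contributes $(\abs{m^2-z}-m^2+E)\abs{u_m}^2=O(\abs{u_m}^2)$ to $\mathcal H(0)$. Thus $\abs{\mathcal H(0)}\lesssim\cB$. Since $N_x=2x/\pi$ on the arc, it follows that $\int_{\rm arc}x\abs{\pa_Nu}^2$ and $\sup\abs{\mathcal H}$ are $O(\cB)$.

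The equation gives $2\int\abs{u_x}^2dy=\mathcal H+M''/2$, and we have
\[
M'(0)\ge c\cG-Cn^{-1/2}\cE,\qquad M(0)\lesssim n^{-1}\cE+n^{-1/2}\cG .
\]
Integrating over $x>0$ yields $\norm{u_x}_W^2\lesssim\cB$. Integrating against $(1-x/2\ell)_+^2$ yields
\begin{equation}\label{near}
\cG+\int_{0<x<\ell}\abs{u_x}^2\lesssim\ell\cB+\ell^{-2}\norm u_W^2,\qquad\ell\ge\ell_0:=n^{-1/2}.
\end{equation}
Next take $g=y$ in \eqref{rellich}, and let $\chi$ be the square of a smooth function rising from $0$ to $1$ on $[\ell/2,\ell]$. Cauchy--Schwarz and \eqref{lagr} give
\begin{equation}\label{far}
\int_{x>\ell}(n^2\abs u^2+\abs{\nabla u}^2)\lesssim\ell^{-1}\cB+\ell^{-2}\int_{0<x<\ell}(\abs{u_x}^2+\abs u^2),\qquad\ell\le1 .
\end{equation}
Integration along horizontal lines shows that
\[
\int_{0<x<\ell_0}\abs u^2\lesssim\ell_0M(0)+\ell_0^2\int_{0<x<\ell_0}\abs{u_x}^2 .
\]
We add this to \eqref{far} with $\ell=\ell_0$, and then use \eqref{near} with $\ell=K\ell_0$:
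\[
\norm u_W^2\lesssim n^{-3/2}\cB+n^{-1}\Big(\cG+\int_{0<x<\ell_0}\abs{u_x}^2\Big)\lesssim Kn^{-3/2}\cB+K^{-2}\norm u_W^2 .
\]
Fixing $K$ large gives $\norm u_W^2\lesssim n^{-3/2}\cB$, and then $\cG\lesssim n^{-1/2}\cB$. Hence $\cB\lesssim\cE+n^{-1/4}\cB$, so $\cB\lesssim\cE$. The remaining estimates in $W$ follow from \eqref{near} and \eqref{far}; for $\ell<\ell_0$ the last one follows from the bound on $\norm u_W$. In $x<0$ they follow from the bound on $\cG$ and the exponential form of the modes $m>n$.
\end{proof}

For $c_0$ small, \eqref{flux} and the lemma give $\abs\beta\le2\abs\alpha$, and so
\begin{equation}\label{byalpha}
\cE\lesssim n\abs\alpha^2,\qquad\norm{u^\sharp}^2\lesssim n^{-1/2}\abs\alpha^2 .
\end{equation}
Prescribing $\alpha$ is a variational problem for $u^\sharp$ whose form is coercive modulo a compact term. By \eqref{byalpha} and the Fredholm alternative, each $\alpha$ determines a unique $u\in\cV_z$, which is holomorphic in $z$. We write $\beta=\cS(z)\alpha$. For real $E$ the matrix $\cS(E)$ is unitary, and we define $Q_E\ge0$ by $\ang{Q_E\alpha,\alpha}=\norm{u^\sharp}^2$.

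The bound \eqref{byalpha} gives only $\operatorname{tr}Q_E\lesssim n^{1/2}$. We shall need the sharp estimate.

\begin{lemma}\label{trace}
For $n^2\le E\le n^2+c_0n$ we have $\operatorname{tr}Q_E\le C$.
\end{lemma}

\begin{proof}
Since $\norm{Q_E}\le C$, it suffices to sum over an orthonormal basis of the subspace of those $\alpha$ for which $u_n'=0$. Put
\[
\cP=\sum_{m\le n}\kappa_m^{-1}(\abs{\alpha_m}^2+\abs{\beta_m}^2),\qquad Y^2=\norm{u^\sharp}^2+\cP .
\]
By unitarity, the sum of $\cP$ over the basis is $O(1)$. We have $\cE\lesssim n^2\cP$. On $\Omega=S_\infty\cap\{x>-3\}$, the explicit form of the modes, Lemma~\ref{wing} and Green's formula give
\[
\norm{u-u^\sharp}_\Omega^2+n^{-2}\norm{u_x}_\Omega^2\lesssim\cP,\qquad\norm u_\Omega+n^{-1}\norm{\nabla u}_\Omega\lesssim Y .
\]

We first move away from the boundary. In \eqref{rellich} take $\chi=1$ for $x\ge-1$ and $\chi=0$ for $x\le-2$. Take $g(\pm\pi/2)=0$, and $g'=1$ for $\abs y\ge1/2$. As $\abs g\lesssim x$ on the arc, the boundary term is $O(\cE)$, and
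\[
\int\chi\abs{u_y}^2\lesssim\int_{\abs y<1/2}\chi\abs{u_y}^2+n^2\cP^{1/2}Y+Y^2 .
\]
Let $\chi_0\in C_c^\infty(\Omega)$ equal $1$ on $[-2,1]\times[-1/2,1/2]$. The region $x>1$ is controlled by Lemma~\ref{wing}. Applying \eqref{lagr} to $\chi$ and to $\chi_0^2$, and noting that $\norm{u^\sharp}^2\lesssim\int\chi\abs u^2$, we obtain $Y^2\lesssim\norm{\chi_0u}^2+\cP$.

Let $\Pi$ be the Fourier projection onto the annulus $\abs{\abs\zeta^2-E}\le Kn$. Since $\norm{(\Delta-E)\chi_0u}\lesssim nY$, we have $\norm{(1-\Pi)\chi_0u}\lesssim Y/K$. Fixing $K$ large, we get
\[
Y^2\lesssim\norm{\Pi\chi_0u^\sharp}^2+\cP .
\]

Split the annulus into the pieces $2^{-i}n<\abs{\zeta_1}\le2^{1-i}n$, for $0\le i<i_0$, and the piece $\abs{\zeta_1}\le2^{1-i_0}n$, where $2^{i_0}\asymp n^{1/2}$. Let $\Pi_i$ be the corresponding projections. The $i$th piece has area $O(2^{-i}n)$, and its horizontal slices have length $O(2^i)$. The latter fact gives $\norm{\Pi_i1_{\abs x<\ell}}^2\lesssim2^i\ell$. If $\ell_i=\ep4^{-i}$ with $\ep$ small and fixed, the terms $\norm{\Pi_i1_{\abs x<\ell_i}\chi_0u^\sharp}^2$ sum to $O(\ep Y^2)$ and can be absorbed.

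It remains to treat $\Pi_i1_{\abs x>\ell_i}\chi_0u^\sharp$. The operator $\Pi_i1_{\abs x>\ell_i}\abs x^{-1/2}\chi_0$ has squared Hilbert--Schmidt norm $O(2^{-i}n\abs{\log\ell_i})$. By Lemma~\ref{wing} and \eqref{byalpha}, the map $\alpha\mapsto1_{\ell_i<\abs x<3}\abs x^{1/2}u^\sharp$ has squared norm $O(n^{-1}\abs{\log\ell_i})$. The sum over the basis and over $i$ is therefore $O\big(\sum_i2^{-i}\abs{\log\ell_i}^2\big)=O(1)$.
\end{proof}

\section{Preliminaries to scattering at the junction}

We now examine the layer $\abs x\lesssim n^{-1/2}$, in the variables $X=x/\sigma$ and $t=y/\pi+1/2$. Put $\tau=\sigma^2(z-n^2)$. To leading order, a wave $e^{in\pi t}\psi(X,t)$ and its reflection satisfy the Dirichlet problem when
\begin{equation}\label{model}
i\psi_t=-\psi_{XX}-\tau\psi\quad(0<t<1),\qquad\psi(X,0)=e^{-iX_+^2}\psi(X,1).
\end{equation}
For $j\ne0$ let $p_j=\sqrt{\tau+2\pi j}$, taken near the positive real axis if $j>0$ and near the positive imaginary axis if $j<0$. Let $\Sigma$ be the space of $f$ with $f''$, $Xf'$ and $(1+X^2)f$ in $L^2(-1,\infty)$.

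\begin{lemma}\label{modellemma}
For small complex $\tau$ there is a continuous solution of \eqref{model} on $\RR\times[0,1]$ such that
\begin{equation}\label{outgoing}
\psi=\psi_0(X)+\sum_{j\ne0}c_je^{-ip_jX-2\pi ijt}\quad(X\le0),\qquad\psi_0'(0)=1,\quad\psi_0(0)=-\fa(\tau).
\end{equation}
The function $\fa(\tau)$ is continuous, and $\Im\fa(0)>0$. Uniformly in $\tau$, the sum $\sum j^2\abs{c_j}^2$ is bounded, $\psi(\cdot,0)$ and $\psi(\cdot,1)$ are bounded in $\Sigma$, and $\psi$ is bounded in $L^2((0,1);\Sigma)$.
\end{lemma}

The constant in Theorem~\ref{second} is $\fa=\fa(0)$.

\begin{proof}
\emph{Step 1: an integral equation.} Let $\omega=e^{i\pi/4}$ and $G_t(X)=(4\pi it)^{-1/2}e^{iX^2/4t}$. Let $\Gamma$ be the contour that comes in along $\Gamma_-=\omega\RR_-$ and goes out along $\Gamma_+=\bar\omega\RR_+$; thus the two halves of the line are rotated in opposite directions. Given $w$, let $w^+$ equal $w$ on the left half of the contour and $e^{-iX^2}w$ on the right half. We seek $w=\psi(\cdot,1)$ as a solution of
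\begin{equation}\label{inteq}
w(X)=e^{i\tau}\int_\Gamma G_1(X-X')w^+(X')\,dX',
\end{equation}
with $w(\omega s)\in e^{\abs s}L^2(\RR_-)$ and $e^{-s^2/2}w(\bar\omega s)\in L^2(\RR_+)$.

In terms of these two functions, the block of the integral operator from $\Gamma_-$ to itself is the heat kernel $(4\pi)^{-1/2}e^{-(s-s')^2/4}$. The other three blocks have kernels $O(e^{-(s^2+s'^2)/4})$, and are compact. We use Krein's theorem \cite{Kr}: if $k\in L^1(\RR)$ and $1-\hat k$ has no zeros, then $f\mapsto f-k*f$, compressed to $L^2(\RR_-)$, is Fredholm, and its index is the winding number of $1-\hat k$ up to sign. After removal of the weight, our symbol at $\tau=0$ is $1-e^{-(p\pm i)^2}$, which has winding number $\pm1$. The transposed block acts on a subspace of $L^2$, where it is injective. So the index is $+1$, and \eqref{inteq} is a Fredholm equation of index one for small $\tau$.

\emph{Step 2: return to the real axis.} Let $w$ solve \eqref{inteq}. All bounds in this step are proportional to the norm of $w$. Formula \eqref{inteq} extends $w$ to an entire function $e^{iX^2/4}B(X)$, where
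\[
B(X)=\mathrm{const}\int_\Gamma e^{-iXX'/2}F(X')\,dX',\qquad F=e^{iX^2/4}w^+ .
\]
Now $F$ has Gaussian decay on $\Gamma$, and $\abs{e^{-iXX'/2}}\le1$ for $X'\in\Gamma$ and $\abs{\arg X}\le\pi/4$. So $B$ and its derivatives are bounded in this sector. On $\Gamma_-$, $w$ and its derivatives are $O(e^{\abs X})$, and on $\Gamma_+$ we have $F=e^{-iX^2/2}B$. Hence the derivatives of $F$ also have Gaussian decay. Since $F$ and $F'$ do not jump at $0$, three integrations by parts give
\begin{equation}\label{Bdecay}
B,\ B',\ B''=O((1+\abs X)^{-3}),\qquad\abs{\arg X}\le\pi/4 .
\end{equation}
In particular $w$ and $e^{-iX_+^2}w$ belong to $\Sigma$.

For $\Im X\le0$, \eqref{Bdecay} allows us to rotate $\Gamma_+$ to $\RR_+$ in \eqref{inteq}. For $X$ on $\Gamma'=\Gamma_-\cup\RR_+$ and $0<t\le1$, define
\[
\psi(X,t)=e^{i\tau t}\int_{\Gamma'}G_t(X-X')w^+(X')\,dX' .
\]
This solves the differential equation in \eqref{model}, and $\psi(\cdot,1)=w$. If one of $X,X'$ is $-\omega s$ and the other is $r$, with $r,s\ge0$, then
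\begin{equation}\label{cross}
\abs{G_t(X-X')}=(4\pi t)^{-1/2}e^{-(s^2+\sqrt2\,rs)/4t}.
\end{equation}

On $\Gamma_-$ we have $\abs\psi+\abs{\psi_X}\lesssim t^{-1/2}e^{\abs X}$, where for $\psi_X$ we move the derivative onto $w^+$. Also $\psi\to w$ there as $t\to0$. So $\psi$ is periodic in $t$ on $\Gamma_-$, and $\psi_j=\int_0^1\psi\,e^{2\pi ijt}dt$ solves $-\psi_j''=(\tau+2\pi j)\psi_j$. For $j\ne0$ the solution $e^{ip_jX}$ grows faster than $e^{\abs X}$ on $\Gamma_-$. Hence $\psi_j=c_je^{-ip_jX}$.

To study $\psi$ on $\RR_+$, let $w_0$ be a polynomial times $e^{-\bar\omega X^2}$ with $w-w_0=O(X^{10})$ at $0$. Write $w=w_0+(w-w_0)$ on $\Gamma_-$. By \eqref{cross}, the contribution of $w-w_0$ to $\psi$ is $O(t^4(1+X)^{-9})$, together with two $X$-derivatives. For $w_0$ we can rotate $\Gamma_-$ to $\RR_-$. The rest of $\psi$ is thus $e^{i\tau t}e^{it\pa_X^2}f$, where $f=w_0$ on $\RR_-$ and $f=w^+$ on $\RR_+$. We have $f'',Xf',(1+X^2)f\in L^2(\RR)$, and the free evolution preserves this class. This gives the required bounds for $X\ge0$, and $\psi(\cdot,0)=w^+$ there.

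Plancherel's theorem in the variable $p^2$, applied to $\int\hat f(p)e^{-itp^2}dp$, shows that $\psi(0,\cdot)\in H^1(0,1)$. As $\psi(0,0)=\psi(0,1)$, we conclude that $\sum j^2\abs{c_j}^2<\infty$. We define $\psi$ for real $X\le0$ by the series in \eqref{outgoing}. Its Cauchy data at $X=0$ match those from the right. The series converges locally uniformly in the closed third quadrant. At $t=0$ and $t=1$ it equals $w$ on $\Gamma_-$, and hence on $\RR_-$. We have now obtained everything except the assertions about $\psi_0$.

\emph{Step 3: the solution radiates.} Let $\tau=0$. The mass of $\psi$ in $X>0$ is the same at $t=0$ and $t=1$, so the total flux through $X=0$ vanishes. This says that
\begin{equation}\label{modelflux}
\Im\big(\psi_0'(0)\overline{\psi_0(0)}\big)=\sum_{j>0}p_j\abs{c_j}^2 .
\end{equation}
We claim that if the right side vanishes then $w=0$.

In that case $\psi_0$ is linear and the remaining terms in \eqref{outgoing} are real exponentials in $X$, so $w=O(1+\abs X)$ in $\Re X\le0$. Since $\psi$ is polynomially bounded, $\psi(\cdot,0)=e^{-i\pa_X^2}w$ in the sense of tempered distributions. In the integral for this backward evolution we insert a factor $e^{\ep X'}$ on $\RR_-$, rotate $\RR_-$ to $\bar\omega\RR_-$, and let $\ep\to0$. The result is
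\[
e^{iX^2/4}\psi(X,0)=\mathrm{const}\int_{\bar\omega\RR_-\cup\RR_+}e^{iXX'/2}B(X')\,dX' .
\]
Here $B=e^{-iX^2/4}w$ has Gaussian decay on $\bar\omega\RR_-$ and is integrable on $\RR_+$. So the right side is holomorphic and bounded for $0\le\arg X\le\pi/4$. For $X>0$ the left side equals $e^{-iX^2/2}B(X)$. It follows that $\abs{B(\omega s)}\lesssim e^{-s^2/2}$ for $s>0$.

By \eqref{Bdecay}, the function $B(\sqrt\zeta)$ is bounded and holomorphic in $\Re\zeta>0$. We have just shown that it decays exponentially along the positive imaginary axis. But a nonzero bounded holomorphic function $f$ on this half-plane has $\int\log\abs{f(iy)}(1+y^2)^{-1}dy>-\infty$. Hence $B=0$, as claimed.

\emph{Step 4: normalization.} By Step 3, at $\tau=0$ the functional $w\mapsto\psi_0'(0)$ is injective on the solutions of \eqref{inteq}. As the index is one, the solution space is one-dimensional and the Fredholm operator is onto. So for small $\tau$ the solution space is a line depending continuously on $\tau$. The values of $\psi_0$ on $\Gamma_-$ are then continuous in $\tau$, and hence so are its Cauchy data. We normalize by $\psi_0'(0)=1$. Then \eqref{modelflux} gives $\Im\fa(0)=\sum_{j>0}p_j\abs{c_j}^2>0$.
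\end{proof}

We transfer this information to the stadium by using $\psi$ as a test function. Put $b_0=(\fa-i)/(\fa+i)$, so that $\abs{b_0}<1$.

\begin{lemma}\label{golden}
For $z\in Z$ and $u\in\cV_z$,
\[
\abs{\beta_n-b_0\alpha_n}\le C\abs{\alpha^\perp}+\vartheta\abs\alpha,
\]
where $\vartheta=\vartheta(n,\tau)\to0$ as $n\to\infty$ and $\tau\to0$.
\end{lemma}

\begin{proof}
Let $\Lambda=n^{1/4}$, and choose $\varphi\in C_c^\infty(0,1)$ with $\int\varphi=1$ and $\int s\varphi(s)\,ds=0$. Put
\[
\Psi(X,t)=\int\psi(X-s/\Lambda,t)\varphi(s)\,ds .
\]
Because the smoothing is one-sided, $\Psi$ still has the form \eqref{outgoing} for $X\le0$. Its coefficients satisfy $\abs{\tilde c_j}\lesssim_k\abs{c_j}(1+\abs{p_j}/\Lambda)^{-k}$ for all $k$, and the Cauchy data of $\psi_0$ change by $O(1/\Lambda)$. Let $\chi=1$ for $x\le1/2$ and $\chi=0$ for $x\ge1$, and put
\[
v=\chi(x)\big(e^{in\pi t}\Psi(X,t)-e^{-in\pi t}\Psi(X,1-t)\big).
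\]
This has the parity of $e_n$. Green's formula reads
\begin{equation}\label{green}
\sum_m(u_m'v_m-u_mv_m')=\int_{\rm arc}v\,\pa_Nu-\int_Wu\,(\Delta-z)v .
\end{equation}

We begin with the interior term. We have $(\Delta-z)(e^{in\pi t}\Psi)=-\pi^{-2}e^{in\pi t}\Psi_{tt}$, and $\Psi_{tt}=-(\pa_X^2+\tau)^2\Psi$ has norm $O(\Lambda^2)$ in $L^2(dX\,dt)$. The cutoff contributes $O(1)$ in the same norm, because $X\psi_X\in L^2$. Thus $\norm{(\Delta-z)v}_W\lesssim\sigma^{1/2}\Lambda^2\lesssim n^{1/4}$. By \eqref{byalpha}, the interior term is $O(\abs\alpha)$.

The lower arc is given by $t=t_0(X)$, where $2\pi nt_0=X^2+O(X^4/n)$ for $x\le1$. On it,
\[
\abs v\lesssim\abs{e(X)}+n^{-1/2}X^2\abs{\Psi(X,0)}+n^{-1/2}X\norm{\Psi_t(X,\cdot)}_{L^2(0,1)},
\]
where $e=e^{iX^2}\Psi(\cdot,0)-\Psi(\cdot,1)$. The same expression with $\psi$ in place of $\Psi$ vanishes on $\RR_+$. So $\norm e_{L^2(\RR_+)}\lesssim\Lambda^{-2}$ and $\norm{e'}_{L^2(0,1)}\lesssim\Lambda^{-1}$. Since also $e(0)=0$, splitting the integral at $X=1/\Lambda$ gives $\int\abs e^2dX/X\lesssim\Lambda^{-3}$. Further, $\norm{X^{1/2}\Psi_t}^2\le\norm{X\Psi_t}\norm{\Psi_t}\lesssim\Lambda$. Hence
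\[
\int_{\rm arc}x^{-1}\abs v^2\lesssim\Lambda^{-3}+\Lambda/n\lesssim n^{-3/4}.
\]
By Lemma~\ref{wing} and \eqref{byalpha}, the arc term in \eqref{green} is $O(n^{1/8}\abs\alpha)$.

On the left of \eqref{green}, the $j$th term of $\Psi$ contributes, up to a fixed constant factor, to the mode $m=n-2j$. The terms with $\abs j\ge n/4$ contribute $O(n^{-\infty}\abs\alpha)$. For the other $j\ne0$ we have $\sigma^2(z-m^2)=p_j^2-2\pi j^2/n$ and $\kappa_m\asymp\sigma^{-1}\abs j^{1/2}$. If $j>0$, the contribution is
\[
\tilde c_j(u_m'+i\sigma^{-1}p_ju_m)=\tilde c_j\kappa_m^{1/2}\big(2i\alpha_m+O(\abs\tau+j/n)(\abs{\alpha_m}+\abs{\beta_m})\big).
\]
Since $\sum j^2\abs{c_j}^2\le C$, these sum to $\sigma^{-1/2}O\big(\abs{\alpha^\perp}+(\abs\tau+n^{-1/2})\abs\alpha\big)$. If $j<0$, the leading parts cancel, leaving $O(\kappa_m\abs{c_ju_m}\abs j/n)$. These sum to $O(\sigma^{-1/2}n^{-3/4}\cG^{1/2})=O(\sigma^{-1/2}n^{-1/2}\abs\alpha)$. Finally, $j=0$ contributes
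\[
-\sigma^{-1/2}\big((1+i\fa(\tau))\alpha_n+(1-i\fa(\tau))\beta_n+O(\abs\alpha/\Lambda)\big).
\]
Multiplying \eqref{green} by $\sigma^{1/2}\asymp n^{-1/4}$ proves the lemma, with $\vartheta\lesssim n^{-1/8}+\abs\tau+\abs{\fa(\tau)-\fa}$.
\end{proof}

We now fix $c_0$ so small that $\abs{b_0}+\vartheta\le1-c$ on $Z$.

\section{Preliminaries to averaging in $L$}

It is convenient to let the modes $m>n$ continue to $x=-\infty$, while the modes $m\le n$ end at $x=-L$. Let $H_L$ be the self-adjoint operator associated with $\int\abs{\nabla u}^2$ on the resulting space. Let $H_L'$ be obtained by also deleting the mode $n$ in $x<0$, which leaves the condition $u_n'=0$. Both have discrete spectrum below $(n+2)^2$.

The passage to $H_L$ costs very little. Let $u$ be a normalized eigenfunction of either the stadium or $H_L$, with eigenvalue $E\in Z$. The modes $m>n$ are exponentially small for $x<-L/2$. Cutting them off there produces $\tilde u$, in the domain of both operators, with
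\begin{equation}\label{transfer}
\norm{\tilde u-u}+\norm{(\Delta-E)\tilde u}=O(e^{-c\sqrt n}).
\end{equation}

For $m<n$, the boundary condition at $x=-L$ is equivalent to $\alpha_m=r_m\beta_m$, where
\[
r_m=\frac{\rho_m+\mu_m}{1+\mu_m\rho_m},\quad\rho_m=\pm e^{2i\nu_mL},\quad\mu_m=\frac{\kappa_m-\nu_m}{\kappa_m+\nu_m},\quad\nu_m=\sqrt{z-m^2}.
\]
These expressions make sense for complex $L$. Let $c_1$ be a small constant, let $q\le c_1n^{1/2}$, and fix real $s,\eta$ with $\abs s\le q$ and $0<\eta\le1$. We move along the curve
\begin{equation}\label{curve}
z=E_{n,q}(L)+s+i\eta,\qquad-c_1\eta n^{-2}\le\Im L\le\min(n^{-1/4},\,2c_1^2n^{1/2}q^{-2}),
\end{equation}
with $\Re L$ near $I$. Then $z\in Z$. The range of $\Im L$ includes $[0,2n^{-1/2}]$, and includes $[0,n^{-1/4}]$ if $q\le n^{1/4}$.

\begin{lemma}\label{dissip}
Assume \eqref{curve}. Let $\abs\varrho\le1$, and let $D$ be the diagonal matrix with entries $r_m$ for $m<n$ and $\varrho$ for $m=n$. Then $1-D\cS(z)$ is invertible. If $\alpha=(1-D\cS(z))^{-1}\gamma$, then
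\begin{equation}\label{key}
h:=2\Re\ang{\alpha,\gamma}-\abs\gamma^2\ \ge\ \ep'\,(c\abs\alpha^2-C\abs\gamma^2),\qquad\ep'=\min(1,n^{1/2}(\Im L)_+).
\end{equation}
\end{lemma}

\begin{proof}
Write $\ep=\Im L$. We have $\Im z=\eta+O(q^2\abs\ep)$. For $c_1$ small this gives $\Im(\nu_mL)\gtrsim\kappa_m\ep_++\eta/\kappa_m$. Also $\abs{\mu_m}\le1/2$ and $\abs{\Im\mu_m}\lesssim\abs{\Im z}/\kappa_m^2$. The identity
\[
\abs{1+\mu\rho}^2-\abs{\rho+\mu}^2=(1-\abs\mu^2)(1-\abs\rho^2)-4\Im\mu\,\Im\rho
\]
now shows that $\abs{r_m}<1$ and $1-\abs{r_m}^2\gtrsim\ep'$.

Suppose that $\alpha-D\beta=\gamma$, where $\beta=\cS(z)\alpha$. Then
\[
h=\abs\alpha^2-\abs{D\beta}^2=(\abs\alpha^2-\abs\beta^2)+(\abs\beta^2-\abs{D\beta}^2).
\]
If $\ep\le0$ then $\Im z>0$, so $\cS(z)$ is a strict contraction by \eqref{flux}, and the lemma follows. If $\ep>0$, then \eqref{flux}, \eqref{byalpha} and \eqref{curve} give
\[
h\ge-Cq^2\ep n^{-1/2}\abs\alpha^2+c\ep'\abs{\beta^\perp}^2\ge\ep'\,(c\abs{\beta^\perp}^2-Cc_1^2\abs\alpha^2).
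\]
Since $\abs{\alpha_n}\le\abs{\beta_n}+\abs\gamma$, Lemma~\ref{golden} gives $\abs\alpha\lesssim\abs{\alpha^\perp}+\abs\gamma\lesssim\abs{\beta^\perp}+\abs\gamma$. For $c_1$ small we obtain \eqref{key}. Taking $\gamma=0$ proves invertibility.
\end{proof}

Taking $\varrho=0$, we find a unique solution with $\alpha_n=1$ and $\alpha_m=r_m\beta_m$ for $m<n$. Let $b$ be its amplitude $\beta_n$; this is a holomorphic function of $L$. The same solution has $\abs\gamma=\abs{1-\varrho b}$ for any $\varrho$, so invertibility forces $\abs b<1$. We define
\[
a=-\frac{u_n}{u_n'}=i\sigma\,\frac{1+b}{1-b},\qquad\text{so that}\quad\Im a>0 .
\]

\begin{lemma}\label{average}
Assume \eqref{curve}, and let $J$ be a real interval of length $n^{-1/2}$ meeting $I$.
\begin{enumerate}
\item If $\abs\zeta=1$ and $r>0$, then $\abs{\{L\in J:\abs{b-\zeta}\le r\}}\le Cr\abs J$.
\item If $q\le n^{1/4}$, then $a/\sigma\to\fa$ uniformly on $\Im L=n^{-1/4}$ as $n\to\infty$.
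\item If $q\le n^{1/4}$, the set of $L\in J$ for which $H_L'$ has an eigenvalue within $\eta$ of $E_{n,q}(L)$ has measure at most $C\eta\abs J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L_J$ be the center of $J$, and $L_*=L_J+in^{-1/2}$. By the properties of harmonic measure in a square, every nonnegative harmonic function $f$ on the region \eqref{curve} satisfies
\begin{equation}\label{harm}
\int_Jf\,dL\le C\abs J\,f(L_*).
\end{equation}
At $L_*$ we have $\ep'=1$, so \eqref{key} gives $\abs\alpha\lesssim\abs\gamma$. In particular $\abs{1-\bar\zeta b(L_*)}\ge c$. Part (1) follows on applying \eqref{harm} to $f=\Re\big(r/(r+1-\bar\zeta b)\big)$, which is at least $1/4$ where $\abs{b-\zeta}\le r$.

In part (2) we have $\tau\to0$ and $\max\abs{r_m}\to0$. So $\abs{\alpha^\perp}=o(\abs\alpha)$, and Lemma~\ref{golden} gives $b\to b_0$.

For part (3), take $s=0$ and $\varrho=1$, and let $L$ be real. Given $\gamma$, let $u\in\cV_z$ have incoming amplitude $\alpha=(1-D\cS)^{-1}\gamma$. Let $w$ consist of $u^\sharp$ together with, for each $m<n$, the solution on $(-L,0)$ with amplitudes $(r_m\beta_m,\beta_m)$. Let $v_j$ be orthonormal eigenfunctions of $H'_L$, with eigenvalues $E_j'$ and incoming amplitudes $\alpha(v_j)$. Green's formula on the two sides of $x=0$ gives
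\[
\eta\norm w^2=h,\qquad(z-E_j')\ang{w,v_j}=2i\ang{\gamma,\alpha(v_j)} .
\]
Let $\sum'$ denote the sum over those $j$ with $\abs{E'_j-E_{n,q}(L)}\le\eta$. Bessel's inequality gives $\sum'\abs{\ang{\gamma,\alpha(v_j)}}^2\le\eta h$. By \eqref{key} we may apply \eqref{harm} to $h+C\abs\gamma^2$. Thus for any fixed matrix $Q\ge0$,
\[
\int_J{\sum}'\ang{Q\alpha(v_j),\alpha(v_j)}\,dL\le C\eta\abs J\operatorname{tr}Q .
\]

It remains to find $Q$, with bounded trace, for which each summand is at least $1$. Put $E_J=E_{n,q}(L_J)$. As $q\le n^{1/4}$, we have $E_j'-E_J=O(1)$. By \eqref{byalpha} and Cauchy's estimate on a disc of radius $cn^{1/2}$, the map $\alpha\mapsto u^\sharp$ has $z$-derivative $O(n^{-3/4})$. Hence, with $\alpha=\alpha(v_j)$,
\[
1=\norm{v_j}^2\le2\ang{Q_{E_J}\alpha,\alpha}+Cn^{-3/2}\abs\alpha^2+C\sum_{m<n}\kappa_m^{-1}\abs{\alpha_m}^2 .
\]
The form on the right has bounded trace by Lemma~\ref{trace}.
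\end{proof}

\section{Proof of \eqref{exist}}\label{sec:exist}

For fixed real $L$ we regard $a$ as a function of $z$. Let $w_z$ be the solution defining it, normalized by $(w_z)_n'=1$ and with the mode $n$ deleted in $x<0$. Then $-w_z$ is $(H_L'-z)^{-1}$ applied to the functional $v\mapsto v_n(0)$. So there is a positive measure $\nu$ on the spectrum of $H'_L$ such that
\begin{equation}\label{herglotz}
a(z)=\int\frac{d\nu(E')}{E'-z},\qquad\norm{w_z}^2=\int\frac{d\nu(E')}{\abs{E'-z}^2}.
\end{equation}

Write $E_0=E_{n,q}(L)$ and $k=\sqrt{z-n^2}$. Let $f_z$ be the solution of $-f''=k^2f$ on $(-L,0)$ that satisfies the boundary condition at $-L$ and $f_z'(0)=1$. Explicitly,
\begin{equation}\label{aR}
f_z(x)=\frac{\sin(kx+(k-k_q)L)}{k\cos((k-k_q)L)},\qquad a_R(z):=f_z(0)=\frac{\tan((k-k_q)L)}{k}.
\end{equation}
Near $E_0$ and off the spectrum of $H_L'$, the eigenvalues of $H_L$ are the roots of
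\begin{equation}\label{secular}
a(E)+a_R(E)=0 .
\end{equation}
They are simple, with eigenfunctions $w_E+f_Ee_n$.

Let $d>0$, put $\delta_1=q/(dn^{1/4})$, and assume that $d$ and $\delta_1$ are below a small constant. Then $q\le n^{1/4}\le dn^{1/2}$. Call $L$ \emph{good} if
\begin{equation}\label{good}
\operatorname{dist}(E_0,\operatorname{spec}H_L')>2d\quad\text{and}\quad\abs{a(E_0+id)}\le n^{-1/2}/d .
\end{equation}
If the second condition fails, then $\abs{b-1}\lesssim d$. So by parts (1) and (3) of Lemma~\ref{average}, the lengths that are not good have measure at most $Cd\abs J$ in each $J$.

Suppose $L$ is good. For $\abs{z-E_0}\le d$ and $E'$ in the spectrum of $H'_L$, we have $\abs{E'-z}\asymp\abs{E'-E_0-id}$. So \eqref{herglotz} gives
\begin{equation}\label{small}
\abs{a'(z)}\le\norm{w_z}^2\lesssim\frac{\Im a(E_0+id)}d\le\frac{\delta_1^2}{q^2},\qquad\abs{a(z)}\lesssim\frac{\delta_1^2d}{q^2}.
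\end{equation}
On $[E_0-d,E_0+d]$ the function $a$ is increasing, while $a_R(E_0)=0$ and $a_R'=\norm{f_E}^2\asymp q^{-2}$. Hence \eqref{secular} has exactly one root $\tilde E$ in this interval, and $\abs{\tilde E-E_0}\lesssim\delta_1^2d$. By \eqref{small}, $\norm{w_{\tilde E}}\lesssim\delta_1\norm{f_{\tilde E}}$. Together with \eqref{aR}, this shows that the normalized eigenfunction of $H_L$ is $\pm\phi_{n,q}+O(\delta_1)$.

By \eqref{transfer}, the stadium has an eigenvalue $E=\tilde E+O(e^{-c\sqrt n})$. Apply \eqref{transfer} again, now to a corresponding eigenfunction $u$. As $\tilde E$ is simple and at distance at least $d/2$ from the rest of the spectrum of $H_L$, the function $u$ is exponentially close to a multiple of the eigenfunction just found. After adjusting its phase,
\begin{equation}\label{conclusion}
\norm{u-\phi_{n,q}}\le C\delta_1,\qquad\abs{E-E_0}\le C\delta_1^2d .
\end{equation}
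To obtain \eqref{exist}, take $d=C'q/(\delta n^{1/4})$ with $C'$ large. If this $d$ is not small, then \eqref{exist} is trivial.

\section{Proof of \eqref{nonexist} and \eqref{count}}

For \eqref{nonexist} we may assume that $n^{1/4}\le q\le cn^{1/2}$. Fix an interval $J$ of length $n^{-1/2}$ meeting $I$, and a point $L_J\in J\cap I$. Put
\[
s=q^2n^{-1/2}\theta_{n,q}(L_J),\qquad z=E_{n,q}(L)+s+i .
\]
Then $\abs s\le Acq$. By \eqref{predicted}, $z-E^*_{n,q}(L)=O(1)$ for $L\in J\cap I$. We choose $c$ so small that \eqref{curve} applies, and that $\abs{k-k_q}L\le\pi/4$ at all energies within $O(1)$ of $z$.

Let $L\in J\cap\mathcal A^*_{n,q}(\delta)$, with eigenpair $(u,E)$. The $n$th mode of $u$ is a multiple of $f_E$, and has norm at least $\delta$. So $\abs{u_n'}\gtrsim\delta q$. The function $w=w_z+f_ze_n$ solves the equation at energy $z$, apart from a jump of size $a+a_R$ in the value of its $n$th mode. Let $\tilde u$ be as in \eqref{transfer}. Green's formula gives
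\[
\norm w^2=\Im(a+a_R),\qquad\abs{a+a_R}\,\abs{u_n'}=\abs{\ang{w,(\Delta-\bar z)\tilde u}}\le C\norm w .
\]
Therefore $\abs{a(z)+a_R(z)}\lesssim(\delta q)^{-2}$.

Regard $a_R$ as a function of $L$ and of $z-E_{n,q}(L)$. By \eqref{aR}, its derivatives in these variables are $O(q^{-1})$ and $O(q^{-2})$ respectively. As $\abs J\lesssim1/q$, there is a real constant $a_J$ such that $a_R(z)=a_J+O(q^{-2})$ throughout $J$. Thus $a=-a_J+O((\delta q)^{-2})$. This means that $b$ lies within $Cn^{1/2}(\delta q)^{-2}$ of a fixed point of the unit circle. Part (1) of Lemma~\ref{average}, summed over intervals $J$ covering $I$, gives \eqref{nonexist}.

We turn to \eqref{count}. By \eqref{nonexist},
\[
\int_IN_L(E)\,dL\lesssim\sum_{n\le\sqrt E}\ \sum_{q\ge1}\min(1,n^{1/2}q^{-2})\lesssim\sum_{n\le\sqrt E}n^{1/4}\lesssim E^{5/8}.
\]
Conversely, let $\delta'=\min(1-\delta,1/2)$. If $q^2\le n^{1/2}/2$, then $\mathcal A_{n,q}(\delta')\subset\mathcal A^*_{n,q}(\delta)$. By \eqref{exist}, each pair with $q\le c'n^{1/4}$ is therefore counted for at least half of the lengths, if $c'$ is small. This proves the first statement.

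For the second, Markov's inequality shows that $N_L(4^j)>j^22^{5j/4}$ only on a set of measure $O(j^{-2})$. Next consider the pairs with $2^j\le n<2^{j+1}$ and $q\le j^{-2}2^{j/4}$. By \eqref{exist} and Markov's inequality, at least half of them are counted, except on a set of measure $O(j^{-2})$. The Borel--Cantelli lemma gives
\[
E^{5/8}(\log E)^{-2}\lesssim N_L(E)\lesssim E^{5/8}(\log E)^2
\]
for almost every $L$ and all large $E$.

\section{Proof of \eqref{cauchy}}

Apply Section~\ref{sec:exist} with $d=\delta_1=(q/n^{1/4})^{1/2}\to0$. The good lengths have measure $\abs I-o(1)$, and \eqref{conclusion} supplies the eigenfunction.

In the notation of \eqref{aR}, the definition of $\xi_n$ says that $(k-k_q)L=-k\sigma\xi_n$. Up to an exponentially small error, \eqref{secular} therefore becomes $\tan(k\sigma\xi_n)=k\,a(\tilde E)$. The right side tends to zero by \eqref{small}. Put $z_0=E_0+i/n$. Since $\abs{\tilde E-E_0}\asymp q^2\abs{a(\tilde E)}$, \eqref{small} also gives
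\[
\abs{a(\tilde E)-a(z_0)}\lesssim\delta_1^2\big(\abs{a(\tilde E)}+1/n\big).
\]
Hence $\xi_n=(1+o(1))\,a(z_0)/\sigma+o(1)$ for good $L$. By part (1) of Lemma~\ref{average}, $a(z_0)/\sigma$ is bounded in probability. So $\xi_n-a(z_0)/\sigma\to0$ in measure.

Fix $\theta>0$. The function $L\mapsto e^{i\theta a(z_0)/\sigma}$ is holomorphic and bounded by $1$ on the rectangle $I+i[0,n^{-1/4}]$. By Cauchy's theorem, its integrals over the bottom and top sides differ by $O(n^{-1/4})$. On the top side it tends to $e^{i\theta\fa}$, by part (2) of Lemma~\ref{average}. Thus the characteristic function of $\xi_n$ tends to $e^{i\theta\fa}$ for $\theta>0$. This is the characteristic function of the Cauchy law with center $\Re\fa$ and width $\Im\fa$.

\section{Proof of \eqref{dim}}

Take $q=1$ and $d=n^{-1/4}\log n$, so that $\delta_1=1/\log n$. Let $B_n$ be the set of $L\in I$ that are not good. By \eqref{conclusion},
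\[
\mathcal X\cap I\subset\bigcup_{n_1}\bigcap_{n\ge n_1}B_n .
\]

We claim that the failure of \eqref{good} persists, up to constants, when $L$ changes by $cdn^{-2}$. For the first condition, we rescale the interval $(-L,0)$ and apply the min-max principle. This shows that the eigenvalues of $H_L'$ near $n^2$ have Lipschitz constant $O(n^2)$ in $L$. For the second, we use \eqref{curve} with $\eta=d$. The function $a$ maps a complex disc of radius $c_1dn^{-2}$ about $L$ into the upper half-plane. By the Schwarz--Pick lemma, $\abs a$ changes by at most a bounded factor on the disc of half that radius.

Lemma~\ref{average} now shows that the $cdn^{-2}$-neighborhood of $B_n$ has measure $O(d\abs J)$ in every interval $J$ of length $n^{-1/2}$. Hence $B_n\cap J$ is covered by $Cn^{3/2}$ intervals of length $dn^{-2}=n^{-9/4}\log n$.

Starting from a large $n_1$, let $n_{i+1}$ be the largest integer with $n_{i+1}^{-1/2}\ge n_i^{-9/4}\log n_i$. Then $n_{i+1}=n_i^{9/2+o(1)}$. Iterating the covering, we cover $\bigcap_{n\ge n_1}B_n$ by at most
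\[
C^in_1^{1/2}(n_1n_2\cdots n_i)^{3/2}=n_i^{27/14+o(1)}
\]
intervals of length $n_i^{-9/4+o(1)}$. Its Hausdorff dimension is therefore at most $\frac{27}{14}\cdot\frac49=\frac67$. Taking countable unions over $n_1$ and $I$ proves \eqref{dim}.

\section{Concluding remarks}

The scale $q^2n^{-1/2}$ in Theorem~\ref{second} is exact, but we have not computed $\fa$. It is determined by the explicit equation \eqref{inteq}. The decay rates found for the stadium in \cite{LBK} are about ten times smaller than those given by their formula for a corner. This suggests that $\Im\fa$ is small, which might explain why the exponent $5/8$ was not seen among the first few thousand eigenfunctions.

We expect \eqref{count} to remain true with no condition on the eigenvalue. To prove this, one would have to show that a mode whose width exceeds the level spacing is really shared among many eigenfunctions. Averaging in $L$ alone does not seem to give that. We also do not know whether $\mathcal X$ is empty. Finally, our results do not answer the question in \cite{BHW} about a polynomial lower bound, for all eigenfunctions, at a positive distance from the rectangle.

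\end{document}
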